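\documentclass[leqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Imm}{\mathrm{Im}\,}
\newcommand{\Ree}{\mathrm{Re}\,}

\title[$2$-jet determination for compact CR submanifolds]{The $2$-jet determination theorem for compact CR submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the germs of automorphisms of a minimal real-analytic CR submanifold of $\C^N$ are determined by their $2$-jets whenever the submanifold lies in a compact real algebraic set. The same holds for the global automorphisms of every smooth compact connected minimal CR submanifold. The codimension is arbitrary, and nothing is assumed about the Levi map.
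\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a point of a CR submanifold $M\subset\C^N$. We ask how many derivatives at $p$ are needed to tell two CR automorphisms of $M$ apart. For Levi non-degenerate hypersurfaces the answer is classical.

\begin{thm}\cite{CM}\label{cm}
At a Levi non-degenerate point of a real-analytic hypersurface, the $2$-jet map is injective on the germs of biholomorphisms that preserve the hypersurface.
\end{thm}

Meylan \cite{Me} showed that this fails in higher codimension. Her example is a Levi generating, Levi non-degenerate quadric of codimension $5$ in $\C^9$. Gregorovi\v c and Meylan \cite{GM} then found quadrics that require jets of arbitrarily high order. Determination by $2$-jets is known for hypersurfaces of finite type in $\C^2$ \cite{ELZ}. In higher dimension it is known under conditions on the Levi map or on a polynomial model, such as strict pseudoconvexity \cite{Tu2} or the existence of a nondefective stationary lift \cite{BM}; see also \cite{BKM}. Without such conditions, Lamel and Mir \cite{LM} proved that if $M$ is compact, real-analytic and minimal, then jets of some order $k$, depending on $M$, suffice at every point.

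In this paper we show that compactness restores the order $2$ in every codimension.
\begin{itemize}
\item \emph{Let $M$ be real-analytic and minimal at $p$. If $M$ lies in a compact real algebraic set, or if $M$ is compact and semialgebraic, then germs of automorphisms at $p$ are determined by their $2$-jets} (Theorem \ref{local}).
\item \emph{Let $M$ be smooth, compact, connected and minimal. Then global CR automorphisms of $M$ are determined by their $2$-jets at any point} (Theorem \ref{global}).
\end{itemize}
The first statement is the main result. It gives the optimal value $k=2$ in the theorem of Lamel and Mir for all algebraic $M$. In both statements the $1$-jet and a single second derivative are in fact enough. Section \ref{ex} shows that neither the minimality at $p$ nor the embedding in $\C^N$ can be dropped. The case of germs on an arbitrary compact real-analytic $M$ is not settled here.

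The proof studies all positive and negative iterates of an automorphism. For a germ, their domains of definition may shrink to a point. The main step is to encode them nevertheless in a uniformly bounded sequence of holomorphic functions on one fixed wedge. A boundary version of H.~Cartan's iteration argument then shows that this sequence is constant.

For finite jet determination in general we refer to \cite{Za1}, \cite{BMR} and the survey \cite{LM2}. Several ingredients below come from earlier work. Lemmas \ref{refl} and \ref{isol} are a form of Zaitsev's double reflection \cite{Za2}, and Lemma \ref{alg} uses the iteration along Segre varieties of Baouendi, Ebenfelt and Rothschild \cite{BER1}. Related extension and parametrization results for algebraic targets are in \cite{HS}, \cite{MZ} and \cite{LM3}. Lou, Qiao, Wang and Zhong \cite{LQWZ} recently extended the Burns--Krantz theorem \cite{BK} to all smoothly bounded domains. They use Cauchy estimates for iterated differences on nested balls, as does Proposition \ref{rigid}; their theorem concerns self-maps of a domain and requires contact of order $3$. The Fourier argument in that proposition is modelled on Gelfand's theorem on doubly power-bounded operators.

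\section{The global theorem}

Throughout, $M\subset \C^N$ is a connected $C^\infty$ CR submanifold of positive dimension. It is \emph{minimal} at $p$ if it contains no CR submanifold through $p$ of smaller dimension and of the same CR dimension.

Let $\xi\in T_pM$. Two $C^2$ maps $F,G$ \emph{agree to second order along $\xi$} if they have the same $1$-jet at $p$ and $(F\circ\gamma)''(0)=(G\circ\gamma)''(0)$ for one, hence every, curve $\gamma$ in $M$ with $\gamma(0)=p$ and $\gamma'(0)=\xi$. This does not depend on coordinates, and it holds if $F$ and $G$ have the same $2$-jet at $p$.

A complex affine projection maps a neighborhood of $p$ in $M$ CR diffeomorphically onto a generic submanifold $M_0\subset\C^m$, with $p$ going to $0$. Let $\iota:M_0\to M$ be its inverse. In suitable linear coordinates $Z=(z,w)\in\C^n\times\C^d$, the manifold $M_0$ is the zero set of
$$v(Z)=\Imm w-\varphi(z,\bar z,\Ree w),\qquad \varphi(0)=0,\quad d\varphi(0)=0 .$$
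In our theorems $M$ cannot be a complex manifold, so $d\ge1$. We identify $T_pM$ with $\C^n\times\R^d$. A \emph{wedge} with edge $\omega'$ and cone $\Gamma$ is a domain
$$W=\{Z_0+(0,iu):\ Z_0\in\omega',\ u\in\Gamma,\ |u|<\epsilon\},$$
where $\omega'$ is a connected open neighborhood of $0$ in $M_0$ and $\Gamma\subset\R^d\setminus\{0\}$ is a nonempty open convex cone. We use the following standard facts.

\begin{thm}[Baouendi--Treves, Tumanov]\label{wedge}
Let $M_0$ be minimal at $0$, and let $\omega$ be an open neighborhood of $0$ in $M_0$. There is a wedge $W$ with edge $\omega'\subset\omega$ such that every continuous CR function $f$ on $\omega$ has an extension that is holomorphic on $W$, continuous on $W\cup\omega'$, and bounded by $\sup_\omega|f|$. If $f$ is $C^2$, the derivatives of order $\le2$ of the extension are also continuous up to $\omega'$.
\end{thm}

Indeed, on a fixed compact neighborhood of $0$ in $\omega$, every $C^k$ CR function is a $C^k$ limit of holomorphic polynomials \cite[Chapter II]{BCH}. By \cite{Tu1}, the polynomial hull of this neighborhood contains a wedge; see also \cite[Chapter VIII]{BER}. Since $M_0$ is generic, the complex derivatives of the polynomials along $M_0$ are combinations of tangential ones, so those of order $\le k$ converge on the hull.

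We also use \emph{boundary uniqueness}: a holomorphic function on a wedge that tends to zero on a nonempty open part of the edge vanishes identically.

\begin{prop}\label{rigid}
Let $W$ be a wedge with cone $\Gamma$, and let $\xi\in\C^n\times\Gamma$. Let $F$ be a holomorphic map to $\C^m$, defined on the part of $W$ near $0$, whose derivatives of order $\le 2$ are continuous up to the edge. Assume that $F(M_0)\subset M_0$ near $0$, and that $F$ agrees with the identity to second order along $\xi$.

Let $(a_j)_{j\in\Z}$ be uniformly bounded holomorphic functions on $W$. Assume that for each $j$ there are points $q\in M_0$, arbitrarily close to $0$, such that $a_{j+1}$ and $a_j$ are continuous up to the edge near $q$ and $F(q)$ respectively, and
\begin{equation}\label{shift}
a_{j+1}=a_j\circ F
\end{equation}
on $M_0$ near $q$. Then all the $a_j$ are equal.
\end{prop}

\begin{proof}
We may assume $|a_j|\le1$. Write $\xi=(\xi',\xi'')$ and $\nu=i\xi$.

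\emph{Step 1: the geometry of the wedge.} Take an open convex cone $\Gamma'\ni\xi''$ with $\overline{\Gamma'}\setminus\{0\}\subset\Gamma$. Since $M_0$ is generic, $F'(0)$ is the identity. Since $v\circ F=0$ on $M_0$, integration along a segment gives
$$v\bigl(F(Z_0+(0,iu))\bigr)=u+o(|u|)\qquad\text{as } (Z_0,u)\to0 \text{ in } M_0\times\Gamma'.$$
So $F(W')\subset W$ for a small wedge $W'\subset W$ with cone $\Gamma'$. By boundary uniqueness, \eqref{shift} holds on $W'$ for every $j$.

For small $\lambda\in\C$ and $h\in\C^m$ we have $v(\lambda\nu+h)=(\Ree\lambda)\xi''+O(|\lambda|^2+|h|)$. Also $\Ree\lambda>|\lambda|^2/2r$ when $|\lambda-r|<r$. Hence there are $c,r>0$ with
\begin{equation}\label{balls}
B(t\nu,ct)\subset W'\quad(0<t<r),\qquad B(\lambda\nu,|\lambda|^2)\subset W\quad(|\lambda-r|<r).
\end{equation}
On the union of the first family of balls, Taylor's formula gives $F(Z)=Z+Q(Z)+o(|Z|^2)$, where $Q$ is a holomorphic homogeneous quadratic map. By hypothesis $Q(\xi)=0$, so $Q(\nu)=0$. Thus there are $C>0$ and a function $\epsilon(t)\ge t$, tending to $0$ with $t$, such that for small $t$
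\begin{equation}\label{move}
|F(Z)-Z|\le C\sigma t^2\qquad\text{if } Z\in B(t\nu,\sigma t),\quad \epsilon(t)\le\sigma\le c .
\end{equation}

\emph{Step 2: iterated differences.} Put $\Delta a_j=a_{j+1}-a_j$ and, for fixed small $t$,
$$S_k(\sigma)=\sup_{j\in\Z}\ \sup_{B(t\nu,\sigma t)}|\Delta^ka_j| .$$
Let $L>2C$, and suppose that $\epsilon(t)\le\sigma$ and $\sigma':=(1+Lt)\sigma\le c$. If $Z\in B(t\nu,\sigma t)$, then $B(Z,L\sigma t^2)\subset B(t\nu,\sigma't)$. We have $\Delta^{k+1}a_j=(\Delta^ka_j)\circ F-\Delta^ka_j$ on $W'$. So \eqref{move} and the Schwarz lemma give
$$S_{k+1}(\sigma)\le(2C/L)\,S_k(\sigma').$$
Let $k(t)$ be the integer part of $(Lt)^{-1}\log(c/\epsilon(t))$. Then $(1+Lt)^{k(t)}\epsilon(t)\le c$, and therefore
\begin{equation}\label{small}
|\Delta^{k(t)}a_j|\le(2C/L)^{k(t)}\ \text{ on } B(t\nu,t^2),\qquad \lim_{t\to0}t\,k(t)=\infty .
\end{equation}

\emph{Step 3: the spectrum.} For a smooth function $\psi=\sum\hat\psi(j)e^{ij\theta}$ on the circle, put $\langle a,\psi\rangle=\sum_j\hat\psi(j)a_j$. This is a bounded holomorphic function on $W$, and $\langle\Delta a,\psi\rangle=\langle a,(e^{i\theta}-1)\psi\rangle$.

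Suppose that $\psi$ vanishes near $\theta=0$, and put $b=\langle a,\psi\rangle$ and $\psi_k=(e^{i\theta}-1)^{-k}\psi$. The $C^2$ norm of $\psi_k$ grows at most exponentially, so $\sum_j|\hat\psi_k(j)|\le C'A^k$ for some $C'$ and $A\ge1$. Take $L=4AC$ in Step 2. Since $b=\langle\Delta^ka,\psi_k\rangle$, the estimate \eqref{small} gives $|b|\le C'2^{-k(t)}$ on $B(t\nu,t^2)$.

Fix a multi-index $\alpha$. By \eqref{balls} and the Cauchy estimates,
$$\beta(\mu)=\mu^{-2|\alpha|}(\partial^\alpha b)(\nu/\mu)$$
is bounded and holomorphic on the half-plane $\Ree\mu>1/2r$, and $\beta(\mu)=O(e^{-T\mu})$ on the real axis for every $T>0$. Apply the Phragm\'en--Lindel\"of principle to $e^{T\mu}\beta(\mu)$, first in the two quadrants and then in the half-plane. This gives
$$|\beta(\mu)|\le e^{-T(\Ree\mu-1/2r)}\sup|\beta|$$
for every $T$, so $\beta=0$. Thus all derivatives of $b$ vanish at $r\nu$, and $b=0$ on $W$.

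It follows that for each $Z\in W$ the distribution $\psi\mapsto\langle a,\psi\rangle(Z)$ is supported at $\theta=0$. Its value at $e^{ij\theta}$, which is $a_j(Z)$, is then a polynomial in $j$. This polynomial is bounded, hence constant.
\end{proof}

\begin{thm}\label{global}
Let $M\subset\C^N$ be a smooth compact CR submanifold, minimal at $p$. There is a nonempty open cone $\Xi\subset T_pM$ with the following property. If $F,G$ are $C^2$ CR diffeomorphisms of $M$ onto a CR manifold $M'$ that agree to second order along some $\xi\in\Xi$, then $F=G$ near $p$. If $M$ is minimal at every point, then $F=G$ on $M$.
\end{thm}

\begin{proof}
Apply Theorem \ref{wedge} with $\omega=M_0$, and put $\Xi=\C^n\times\Gamma$. Replacing $F$ by $G^{-1}\circ F$, we may assume that $G$ is the identity. The projection $F_0$ of $F\circ\iota$ to $\C^m$ is a $C^2$ CR map on $M_0$, so it extends to $W$. Near $0$ we have $F\circ\iota=\iota\circ F_0$.

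Fix $l\le N$, and let $a_j$ be the extension to $W$ of the $l$-th component of $F^j\circ\iota$. These functions are uniformly bounded because $M$ is compact, and $a_{j+1}=a_j\circ F_0$ on $M_0$ near $0$. By Proposition \ref{rigid}, $a_1=a_0$. Hence $F$ is the identity near $p$.

If $M$ is minimal everywhere, Theorem \ref{wedge} and boundary uniqueness show that the interior of the fixed point set of $F$ is closed. It is therefore all of $M$.
\end{proof}

\section{The local theorem}

In this section $M$ is real-analytic and minimal at $p$, and one of the following holds:
\begin{enumerate}[(i)]
\item $M$ is contained in a compact real algebraic set $V\subset\C^N$;
\item $M$ is compact and semialgebraic.
\end{enumerate}
In case (i) put $S=V$. In case (ii) put $S=M$ and let $V$ be the real Zariski closure of $M$, so that $\dim V=\dim M$. In both cases $S$ is a compact real-analytic subset of $\C^N$. By a theorem of Diederich and Forn\ae ss \cite{DF}, such a set contains no germ of a complex curve. Write $V=\{Y:\rho(Y,\bar Y)=0\}$ with one real-valued polynomial $\rho$, of degree $\kappa$.

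The map $\iota$ extends to a holomorphic embedding near $0$. Let $\M\subset\C^m_Z\times\C^m_\zeta$ be the complexification of $M_0$, and write $\zeta=(\chi,\tau)\in\C^n\times\C^d$. We take $\M$ small, connected and invariant under $(Z,\zeta)\mapsto(\bar\zeta,\bar Z)$. We use $x=(Z,\chi)$ as coordinates on it. The points $q^\sharp=(q,\bar q)$, $q\in M_0$, form a maximally totally real submanifold of $\M$.

The projections $\pi_1(x)=Z$ and $\pi_2(x)=\zeta$ are submersions. Choose holomorphic frames $L_1,\dots,L_n$ of $\ker d\pi_1$ and $L_{n+1},\dots,L_{2n}$ of $\ker d\pi_2$. For real-analytic manifolds minimality is equivalent to finite type \cite{BER}. So, after shrinking $\M$,
\begin{equation}\label{type}
\text{the $L_i$ and their iterated brackets span $T\M$ at every point.}
\end{equation}
All polydiscs are centered at $0$. We write $\K(U)$ for the field of fractions of $\OO(U)$, and $\bar h(\zeta)=\overline{h(\bar\zeta)}$.

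Call a germ of a holomorphic map $H:(\C^m,q)\to\C^N$, with $q\in M_0$, \emph{admissible} if it has generic rank $m$ and $H(M_0)\subset S$. Let $E(H)$ be the space of polynomials $P(Z,\eta)$ of degree $\le\kappa$ in $\eta\in\C^N$, with coefficients meromorphic in $Z$ at $q$, such that
$$P(Z,\bar H(\zeta))=0\quad\text{on $\M$ near $q^\sharp$.}$$
It contains $\rho(H(Z),\eta)$. Order the monomials in $\eta$ once and for all. Let $\Lambda(H)$ be the matrix whose rows form the reduced echelon basis of $E(H)$ over the field of meromorphic germs. If $F$ is a germ of a biholomorphism that sends $M_0$ to $M_0$, then $(F,\bar F)$ preserves $\M$, and so
\begin{equation}\label{nat}
\Lambda(H\circ F)=\Lambda(H)\circ F .
\end{equation}

\begin{lem}\label{refl}
Let $H$ be admissible at $q$. As germs on $\M$, the entries of $\Lambda(H)(Z)$ lie in the field generated by $\OO(\M)$ and the components of the derivatives $(\partial^\alpha\bar H)(\zeta)$, $|\alpha|\ge 0$. Moreover, the formation of $\Lambda(H)$ commutes with analytic continuation of $H$ along $M_0$.
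\end{lem}

\begin{proof}
Let $\mu(x)$ be the column of monomials of degree $\le\kappa$ in $\bar H(\zeta)$. Let $E'$ be the space of rows $P$, meromorphic in $x$ at $q^\sharp$, with $P\cdot\partial_\chi^\alpha\mu=0$ for all $\alpha$. It contains $E(H)$ and is stable under each $\partial/\partial\chi_i$. The derivative of a row of its reduced echelon basis vanishes in every pivot position, so it is zero. This basis therefore depends only on $Z$ and equals $\Lambda(H)$. Its entries are quotients of minors of the matrix $(\partial^\alpha_\chi\mu)$, which gives both statements.
\end{proof}

Let $\Lambda(Z)$ be a reduced echelon matrix with meromorphic entries, with rows $P_i(Z,\eta)$. Let $\rho_i(Y)$ be the coefficient in $\rho(Y,\eta)$ of the pivot monomial of $P_i$. Consider the following equations for $Y=(Y_1,\dots,Y_N)$:
\begin{equation}\label{sys}
\begin{cases}
\rho(Y,\eta)=\sum_i\rho_i(Y)P_i(Z,\eta)&\text{identically in }\eta,\\
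\bar P_i(\zeta,Y)=0&\text{for all } i.
\end{cases}
\end{equation}
They have degree $\le\kappa$ in $Y$, and their coefficients are polynomials in the entries of $\Lambda(Z)$ and $\bar\Lambda(\zeta)$. Over an algebraically closed field they have at most $\kappa^N$ isolated solutions, by B\'ezout's inequality. Each isolated solution is algebraic over the field generated by the coefficients.

\begin{lem}\label{isol}
Let $H$ be admissible at $q$ and $\Lambda=\Lambda(H)$. Then $Y=H(Z)$ is an isolated solution of \eqref{sys} over the algebraic closure of the field of meromorphic germs on $\M$ at $q^\sharp$.
\end{lem}

\begin{proof}
The first equation holds because $\rho(H(Z),\eta)\in E(H)$. The others are the conjugates of $P_i(Z,\bar H(\zeta))=0$.

Choose $q'\in M_0$ near $q$ such that $\Lambda$ is holomorphic at $q'$ and $V$ coincides with $S$ near $H(q')$. The second condition is automatic in case (i). In case (ii), $H:M_0\to M$ is a local diffeomorphism on a dense open set, and the singular set of $V$ has smaller dimension than $M$. So we can take $H(q')$ to be a nonsingular point of $V$, and then the condition holds.

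Evaluate the coefficients of \eqref{sys} at $(q',\bar q')$. Every solution $Y\in\C^N$ of the resulting system has $P_i(q',\bar Y)=0$ for all $i$, and hence $\rho(Y,\bar Y)=0$. The solutions thus form a complex algebraic subset of $V$. Since $S$ contains no complex curve, $H(q')$ is an isolated point of this subset.

Let $\mathcal R$ be the $\C$-algebra generated by the entries of $H(Z)$, $\Lambda(Z)$ and $\bar\Lambda(\zeta)$. It is an integral domain, and \eqref{sys} defines a family of varieties over $\operatorname{Spec}\mathcal R$ with a section $H$. The local dimension of the fibers along a section is upper semicontinuous, by Chevalley's theorem. It is zero at the point given by evaluation at $(q',\bar q')$, so it is zero at the generic point.
\end{proof}

\begin{lem}\label{alg}
There is a polydisc $U\subset\C^m$ such that the components of every admissible germ at $0$ are algebraic over $\K(U)$.
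\end{lem}

\begin{proof}
Let $\ell=\dim_\C\M$. There are fields $L_{i_1},\dots,L_{i_\ell}$ such that, with
$$\Phi_t=\exp(t_\ell L_{i_\ell})\circ\dots\circ\exp(t_1L_{i_1}),$$
the map $t\mapsto\Phi_t(0)$ has generic rank $\ell$. To see this, add the fields one at a time. If at some stage none of them raised the generic rank, all the $L_i$ would be tangent to a submanifold of dimension less than $\ell$, contrary to \eqref{type}.

Put $\Psi(t,s,x)=\Phi_s^{-1}(\Phi_t(x))$. Choose a polydisc $T=T_0\times T_0\times X_0$ on which this composition of $2\ell$ flows is defined, with all the intermediate points $x_0=x,x_1,\dots,x_{2\ell}=\Psi$ in $\M$. Each $x_i:T\to\M$ is a submersion with $x_i(0)=0$. Two consecutive ones have the same image under $\pi_1$ or under $\pi_2$.

Fix $t^*\in T_0$ at which $t\mapsto\Phi_t(0)$ has rank $\ell$. The implicit function theorem gives a holomorphic map $\theta(y,s,x)\in T_0$, defined for $y$ in a polydisc $U\times U'\subset\M$ and $(s,x)$ near $(t^*,0)$, such that
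$$\Psi(\theta(y,s,x),s,x)=y,\qquad\theta(0,t^*,0)=t^* .$$
These choices depend only on $M_0$.

Now let $H$ be admissible at $0$, and put $\Lambda=\Lambda(H)$. Let $J(x)$ be the family of the components of all $(\partial^\alpha H)(Z)$ and $(\partial^\alpha\bar H)(\zeta)$. Let $\mathcal A$ be the field of meromorphic germs at $0\in T$ that are algebraic over the field generated by $\OO(T)$ and $J(x_0)$. It is stable under partial derivatives.

We claim that $J(x_i)\subset\mathcal A$ for all $i$. Assume this for $i$, and suppose that $x_i=(Z,\zeta)$ and $x_{i+1}=(Z',\zeta)$; the other case is symmetric under conjugation. Lemma \ref{refl}, pulled back by $x_{i+1}$, shows that $\Lambda(Z')$ has entries in $\mathcal A$. Its conjugate, pulled back by $x_i$, shows the same for $\bar\Lambda(\zeta)$. By Lemma \ref{isol}, $H(Z')$ has components in $\mathcal A$. Since $Z'$ is a submersion holomorphic on $T$, differentiation and Cramer's rule give the same for all $(\partial^\alpha H)(Z')$. This proves the claim.

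Each component $H_l$ therefore satisfies, near $0\in T$, a relation
\begin{equation}\label{rel}
\sum_{i=0}^hc_i(t,s,x)\,H_l(\pi_1\Psi(t,s,x))^i=0,\qquad c_h\not\equiv0,
\end{equation}
where the $c_i$ are polynomials in $J(x)$ with coefficients in $\OO(T)$. In particular they are holomorphic for all $(t,s)\in T_0\times T_0$ and small $x$. Since $\Psi(t,t,0)=0$, the left side of \eqref{rel} is holomorphic near the connected set $\{(t,t,0):t\in T_0\}$. Hence \eqref{rel} holds near $(t^*,t^*,0)$.

Fix $(s,x)$ sufficiently close to $(t^*,0)$, with $c_h(\cdot,s,x)\not\equiv0$, and substitute $t=\theta(y,s,x)$. We get a polynomial equation for $H_l(\pi_1y)$, valid for small $y$, with coefficients in $\OO(U\times U')$. It is nontrivial because $\theta(\cdot,s,x)$ is an open map. It remains to fix the $U'$-coordinate of $y$ at a small generic value.
\end{proof}

The continuation of $H$ to $U$ may be multivalued. The next lemma shows that the continuation of $\Lambda(H)$ is not.

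\begin{lem}\label{mero}
There is a polydisc $U_1\subset U$ such that, for every admissible germ $H$ at $0$, the entries of $\Lambda(H)$ belong to $\K(U_1)$.
\end{lem}

\begin{proof}
Choose a polydisc $X=U_1\times U_1'\subset\M$ with $\pi_1(X)\cup\pi_2(X)\subset U$. Let $f$ be an entry of $\Lambda(H)$, viewed as a germ on $X$.

By Lemmas \ref{refl} and \ref{alg}, $f$ is a rational expression over $\OO(X)$ in finitely many functions of $\zeta$ that are algebraic over $\K(U)$. So $f$ continues meromorphically along all paths in $X\setminus D_2$, where $D_2=\{\delta_2(\zeta)=0\}$ for some nonzero $\delta_2\in\OO(U)$. It also follows that $f$ is algebraic over $\K(X)$. As $f$ depends only on $Z$, it is algebraic over $\K(U_1)$. So $f$ continues along all paths in $X\setminus D_1$, where $D_1=\{\delta_1(Z)=0\}$ for some nonzero $\delta_1\in\OO(U_1)$. Here paths start at a base point near $0$ outside $D_1\cup D_2$.

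All the $L_i$ would be tangent to a common irreducible component of $D_1$ and $D_2$. By \eqref{type} there is no such component. Since $X$ is simply connected, the fundamental group of $X\setminus(D_1\cup D_2)$ is generated by conjugates of small loops around smooth points of $D_1\cup D_2$ that lie on only one of the two sets. Each such generator is contractible in the complement of the other set, and so leaves $f$ unchanged.

Thus $f$ is single-valued on $X\setminus(D_1\cup D_2)$. Let $c\in\OO(U_1)$ be the leading coefficient of a polynomial equation for $f$. Then $cf$ is locally bounded on $X$, so it extends holomorphically to $X$. The extension does not depend on $\chi$, and hence $f\in\K(U_1)$.
\end{proof}

Fix a polydisc $X_2=U_2\times U_2'\subset\M$ with $\pi_1(X_2)\cup\pi_2(X_2)\subset U_1$. Fix also an open neighborhood $\omega$ of $0$, relatively compact in $\{q\in M_0:q^\sharp\in X_2\}$. Let $W$ be the wedge given by Theorem \ref{wedge}, shrunk so that $W\subset U_2$. Let $R\ge1$ be a bound for the coordinates on $S$.

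For a reduced echelon matrix $\Lambda$ with entries in $\K(U_1)$ and for $q\in\omega$, let $\B_\Lambda(q)$ be the set of \emph{all} admissible germs $H$ at $q$ with $\Lambda(H)=\Lambda$.

\begin{lem}\label{sums}
For every such $\Lambda$ the following holds.
\begin{enumerate}
\item Each $\B_\Lambda(q)$ has at most $\kappa^N$ elements.
\item There are nonzero polynomials $A_1,\dots,A_N$ in one variable over $\OO(U_2)$ such that $A_l(Z,H_l(Z))=0$ for all $q\in\omega$ and $H\in\B_\Lambda(q)$.
\item There is a nonzero $\delta\in\OO(U_2)$ such that, for $1\le l\le N$ and $k\ge0$, the function
$$a(q)=\sum_{H\in\B_\Lambda(q)}H_l(q)^k$$
is, on the part of the edge where $\delta\ne0$, the continuous boundary value of a holomorphic function on $W$ bounded by $\kappa^NR^k$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{isol}, the elements of all the sets $\B_\Lambda(q)$ are isolated solutions of one system \eqref{sys} with coefficients in $\K(X_2)$. This gives (1). It also gives nonzero polynomials $A_l$ over $\OO(X_2)$, independent of $q$ and $H$, with $A_l(Z,\chi,H_l(Z))=0$ near $q^\sharp$. For $Z$ near $q$ this identity persists for all $\chi\in U_2'$. Fixing a generic $\chi$ gives (2).

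We may take the $A_l$ square-free and of positive degree. Let $\delta$ be the product of their leading coefficients and discriminants. Near a point of $\omega$ where $\delta\neq0$, the roots of the $A_l$ are holomorphic, and they combine into finitely many holomorphic maps $H$. For each of these maps the condition $H\in\B_\Lambda(q)$ is locally constant in $q\in M_0$. This follows from the identity theorem, the analyticity of $S$ and Lemma \ref{refl}. So on $\omega\setminus\{\delta=0\}$ the function $a$ is locally the restriction of a holomorphic function, and $|a|\le K:=\kappa^NR^k$.

For $i\ge1$, extend $\delta a^i$ by zero to a continuous function on $\omega$. We claim that it is CR. Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. A CR vector field applied to $\vartheta(|\delta|/\epsilon)\,\delta a^i$ gives a function that is locally bounded, uniformly in $\epsilon$, and vanishes outside $\{0<|\delta|\le2\epsilon\}$. It tends to zero in $L^1_{\rm loc}$ as $\epsilon\to0$, which proves the claim.

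Let $g_i$ be the extension of $\delta a^i$ to $W$. By boundary uniqueness, $g_i=\delta\,(g_1/\delta)^i$ where $\delta\ne0$. Hence
$$|\delta|\,|g_1/\delta|^i\le K^i\sup_\omega|\delta| .$$
Taking $i$-th roots and letting $i\to\infty$, we get $|g_1/\delta|\le K$ on $W\setminus\{\delta=0\}$. By Riemann's extension theorem $g_1/\delta$ is holomorphic on $W$. This proves (3).
\end{proof}

The wedge and the bound in Lemma \ref{sums} do not depend on $\Lambda$. We can now prove the main result.

\begin{thm}\label{local}
Let $M\subset\C^N$ be a real-analytic CR submanifold of any codimension, minimal at $p$. Assume that $M$ is contained in a compact real algebraic set, or that $M$ is compact and semialgebraic. There is a nonempty open cone $\Xi\subset T_pM$ with the following property. If $F,G:(M,p)\to(M',p')$ are germs of real-analytic CR diffeomorphisms that agree to second order along some $\xi\in\Xi$, then $F=G$.

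In particular, if $M$ is generic, germs at $p$ of biholomorphisms that send $M$ to $M$ are determined by their $2$-jets.
\end{thm}

\begin{proof}
Put $\Xi=\C^n\times\Gamma$, where $\Gamma$ is the cone of $W$. We may assume that $G$ is the identity. We view $F$ as a germ of a biholomorphism of $(\C^m,0)$ that preserves $M_0$. The germs $\iota\circ F^j$, $j\in\Z$, are admissible at $0$. By Lemma \ref{mero}, the matrices $\Lambda_j=\Lambda(\iota\circ F^j)$ have entries in $\K(U_1)$. Let $A_{j,l}$ and $\delta_j$ be given by Lemma \ref{sums} for $\Lambda_j$.

By \eqref{nat}, $\Lambda_{j+1}=\Lambda_j\circ F$ near $0$. Using \eqref{nat} again, we see that for $q\in M_0$ near $0$ the map $H\mapsto H\circ F$ is a bijection
$$\B_{\Lambda_j}(F(q))\longrightarrow\B_{\Lambda_{j+1}}(q).$$
Fix $l$ and $k$, and let $a_j$ be the holomorphic function on $W$ given by Lemma \ref{sums}(3) for $\Lambda_j$. These functions are uniformly bounded. They satisfy \eqref{shift} on $M_0$ near every small $q$ with $\delta_{j+1}(q)\,\delta_j(F(q))\ne0$. Such points are dense near $0$, because $M_0$ is generic. By Proposition \ref{rigid}, $a_j=a_0$ for all $j$.

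Now fix $j$, and let $q\in M_0$ be small with $\delta_0(q)\delta_j(q)\ne0$. The finite families
$$\bigl(H_l(q)\bigr)_{H\in\B_{\Lambda_j}(q)}\qquad\text{and}\qquad\bigl(H_l(q)\bigr)_{H\in\B_{\Lambda_0}(q)}$$
have the same power sums of all orders $k\ge0$, so they coincide up to order. The germ of $\iota\circ F^j$ at $q$ belongs to $\B_{\Lambda_j}(q)$. Hence the function $A_{0,l}\bigl(Z,(\iota\circ F^j)_l(Z)\bigr)$ vanishes at all these points $q$, and so vanishes identically.

The polynomials $A_{0,l}$ do not depend on $j$. So there are only finitely many distinct germs $\iota\circ F^j$, and $F^j$ is the identity for some $j\ge1$. If $F$ were not the identity, the lowest homogeneous term $P$ of $F-\mathrm{id}$ would have degree at least $2$. The lowest term of $F^j-\mathrm{id}$ would then be $jP\ne0$, a contradiction.
\end{proof}

\begin{rem}
By \cite{MMZ}, a germ of a $C^\infty$ CR map from a minimal real-analytic CR submanifold into a real algebraic CR submanifold without complex curves is real-analytic. So when $M$ is compact and semialgebraic, Theorem \ref{local} holds for germs of $C^\infty$ CR diffeomorphisms, which is the setting of \cite{LM}.
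\end{rem}

\begin{rem}
Hypothesis (i) concerns only one of the equations of $M$, and it puts no restriction on any finite jet of $M$. Indeed, for a real polynomial $P$ the set
$$\Imm w_1=P(Z,\bar Z)+|Z|^{2k}$$
is compact as soon as $2k>\max(1,\deg P)$. The remaining equations may be arbitrary real-analytic ones, as long as $M$ is a minimal CR submanifold.
\end{rem}

\section{The examples}\label{ex}

The unit sphere shows that $1$-jets do not suffice in Theorems \ref{global} and \ref{local}. The next example shows that minimality is needed at the point $p$ itself.

\begin{prop}
For every odd $k\ge3$ there is a compact, real-analytic, semialgebraic generic submanifold of codimension $2$ in $\C^3$ with the following properties. It is minimal on a dense open set, and it has a nontrivial global real-analytic CR automorphism whose $k$-jet at some point is that of the identity.
\end{prop}

\begin{proof}
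The polynomial $f(x)=x+x^k$ is a diffeomorphism of $\R$ and has no real critical value. So for small $\epsilon>0$ it has an inverse branch $g$ on the strip $|\Imm t|<2\epsilon$ that is real on $\R$. Choose $x_0$ with $|\Imm f(x_0)|>2\epsilon$, and identify $\mathbb P^1\setminus\{x_0\}$ with $\C$. With $S^3$ the unit sphere of $\C^2$, put
$$M=\{(z,g(t)):\ z\in S^3,\ \Imm t=\epsilon|z_1|^2\}\ \cup\ (S^3\times\{\infty\}).$$
This set is compact and semialgebraic. Near $x=\infty$ use the coordinate $y=f(x)^{-1/k}=1/x+\cdots$. There $M$ is given by
$$z\in S^3,\qquad y=s\,(1+i\epsilon|z_1|^2s^k)^{-1/k},\quad s\in\R\text{ small}.$$
So $M$ is a real-analytic generic submanifold. The automorphism $t\mapsto t+1$ extends across $y=0$ as $y\mapsto y(1+y^k)^{-1/k}=y+O(y^{k+1})$.

Suppose that $M$ were not minimal at a point with $x\ne\infty$. The local CR orbit would then be the graph of a real-analytic CR function $t$ on a piece of $S^3$, with $\Imm t=\epsilon|z_1|^2$. After complexification, $t(z)-\bar t(\chi)=2i\epsilon z_1\chi_1$ whenever $z_1\chi_1+z_2\chi_2=1$. So $t$ would be affine on an open family of lines, hence affine. Then $z_1\chi_1$ would differ from an affine function by a multiple of $z_1\chi_1+z_2\chi_2-1$, which is impossible.
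\end{proof}

\begin{rem}
Theorem \ref{global} holds for compact CR submanifolds of Stein manifolds, since these embed in $\C^N$. It fails for abstract compact CR manifolds, even Levi non-degenerate ones.

To see this, let $\mathcal Q\subset\C^4_z\times\C^5_w$ be the quadric of \cite{Me}. The automorphism found there adds to $z_3$ and $z_4$ linear combinations of the cubic monomials $w_aw_bz_c$, with $a,b\ne3$ and $c\le2$, and fixes the other coordinates. It commutes with the dilation of $\mathcal Q$ given by
$$(z,w)\mapsto(2z_1,2z_2,32z_3,32z_4,\ 4w_1,4w_2,64w_3,4w_4,4w_5).$$
So it descends to the quotient of $\mathcal Q\setminus\{0\}$ by this dilation, which is compact, Levi generating and Levi non-degenerate. At the image of the point $z=(0,0,1,0)$, $w=0$, its germ is not the identity, but its $2$-jet is that of the identity.
\end{rem}

\end{document}
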